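\documentclass[12pt]{amsart}
\usepackage{fullpage,amsfonts,amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\BC}{\operatorname{BC}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ps}[1]{[\![#1]\!]}

\begin{document}

\title{Newton Polygons of $T_2$ and Cauchy Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give an elementary proof of the Buzzard-Calegari conjecture on the $2$-adic Newton polygon of the Hecke operator $T_2$ in level one. It contains the truncated version that Chiriac and Jorza verified by computer for large weights. We first show that a matrix which is almost Hankel, in a $2$-adic sense, has its Newton polygon determined by its leading minors. An integration by parts then reduces $T_2$ to a Cauchy matrix, and a partial fraction expansion shows that this matrix is almost Hankel.
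\end{abstract}

\maketitle

\section{Introduction}

Fix an even weight $2k\geq 12$, and write $S_{2k}$ for the space of cusp forms of this weight on $\SL_2(\ZZ)$ and $m$ for its dimension. On $q$-expansions the Hecke operator at $2$ is
\[T_2=U+2^{2k-1}V,\qquad U\sum c_nq^n=\sum c_{2n}q^n,\qquad V\sum c_nq^n=\sum c_nq^{2n}.\]

The $2$-adic valuations of its eigenvalues are called the $T_2$-slopes. Their study goes back to the congruences of Hatada \cite{hatada}, and Emerton \cite{emerton} found the smallest slope in each weight. All of them can be read from the Newton polygon of
\[P_{T_2}(X)=\det(1-T_2X\mid S_{2k}).\]
Here the Newton polygon $N(P)$ of $P=\sum b_nX^n$ is the lower convex hull of the points $(n,v_2(b_n))$. We refer to a vertex by its abscissa, and count the endpoints as vertices.

Buzzard and Calegari \cite[Conjecture 1]{bc} proposed a closed formula.

\begin{conjecture}[Buzzard-Calegari]\label{c:bc}
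The polygon $N(P_{T_2})$ equals the Newton polygon $N_{\BC}$ of
\[P_{\BC}(X)=1+\sum_{n=1}^m\kappa_1\cdots\kappa_nX^n,\qquad
\kappa_n=\frac{2^{2n}(2k-8n)!\,(2k-8n-3)!\,(2k-12n-2)}{(2k-12n)!\,(2k-6n-1)!}.\]
\end{conjecture}

In the same paper they proved its analogue for overconvergent forms of weight $0$. Conjecture \ref{c:bc} is a forerunner of the ghost conjecture of Bergdall and Pollack \cite{bp}, which Liu, Truong, Xiao and Zhao \cite{ltxz} proved for $p\geq 11$ under a genericity hypothesis. For $p=2$, the progress note \cite{note} announces a formula for the leading minors of $U$ in nonpositive weights divisible by $12$, and a treatment of the minors of order at most five in those weights.

The result closest to ours is due to Chiriac and Jorza \cite[Theorem 2]{cj}. Write $N^{\leq n}$ for the part of a polygon $N$ over $[0,n]$, and $P^{\deg\leq n}$ for the truncation of a polynomial. They showed that for $k\gg0$ the polygon $N_{\BC}$ has a vertex $n\in[7,15]$, that $N_{\BC}^{\leq n}=N(P_{T_2}^{\deg\leq n})$ for each such vertex, and that $N(P_{T_2}^{\deg\leq15})$ lies on or above $N_{\BC}$. Their proof combines the trace formula, the $p$-adic subspace theorem, and a machine search through more than a thousand $2$-adic balls. The bound on $k$ is ineffective.

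We prove the following, which contains their theorem.

\begin{theorem}\label{t:main}
Let $2k\geq12$.
\begin{enumerate}
\item $N(P_{T_2})=N_{\BC}$.
\item Consecutive vertices $n<n'$ of $N_{\BC}$ satisfy $n'\leq 2n+2$. In particular, for $k\geq44$ there is a vertex in $[7,14]$.
\item $N_{\BC}^{\leq n}=N(P_{T_2}^{\deg\leq n})$ for every vertex $n$, and $N(P_{T_2}^{\deg\leq d})\geq N_{\BC}$ for every $d$.
\end{enumerate}
\end{theorem}

The proof uses only finite matrices and needs no computer. Its outside inputs are Cauchy's determinant and classical facts about $E_4$, $E_6$ and $\Delta$.

From \cite{bc} we take the coordinate $2^6\Delta(2\tau)/\Delta(\tau)$, and the plan of factoring the operator as $GDG'$ with $G\equiv G'\equiv I\pmod 2$. In weight $0$ Buzzard and Calegari do this with $D$ diagonal, and they note that in other weights the outer factors are not integral. We let $D$ be block diagonal and never compute the factors. They exist because the relevant matrix satisfies an equation which makes it a Hankel matrix modulo $2$, and which survives Gaussian elimination.

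The factorization also gives the integrality of slopes predicted by Buzzard \cite{buzzard}.

\begin{corollary}\label{cor}
For every normalized eigenform $\sum a_nq^n$ in $S_{2k}$, the valuation $v_2(a_2)$ is an integer.
\end{corollary}

The linear algebra is in \S\ref{s:hankel}. In \S\ref{s:hecke} we pass from $T_2$ to a Cauchy matrix, which we study in \S\ref{s:cauchy}. Theorem \ref{t:main} and Corollary \ref{cor} are deduced in \S\ref{s:bc}.

\section{Valuations of almost Hankel matrices}\label{s:hankel}

All matrices have entries in $\QQ_2$. Two matrices are congruent modulo $2^c$ if their difference has entries in $2^c\ZZ_2$. We denote by $M_{[n]}$ the upper left $n\times n$ submatrix of $M$. We write $M\sim M'$ if $M=GM'G'$ for square matrices $G,G'$ congruent to the identity modulo $2$. This is an equivalence relation, and multiplying rows or columns by $2$-adic units preserves each class.

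A \emph{block of slope} $\mu\in\ZZ$ is a matrix $2^\mu C$, where $C$ is a $d\times d$ matrix over $\ZZ_2$ with $C_{ij}$ odd for $i+j=d+1$ and even for $i+j>d+1$. Such a $C$ is invertible over $\ZZ_2$. A matrix $D$ is \emph{standard} if it is block diagonal, with blocks of strictly increasing slopes. Its polygon $N_D$ starts at the origin and has a side of width $d$ and slope $\mu$ for each block of size $d$ and slope $\mu$.

The first part of the next lemma is a block version of \cite[Lemma 5]{bc}.

\begin{lemma}\label{l:standard}
Suppose $M\sim D$ with $D$ standard.
\begin{enumerate}
\item Both $\det(1-XM)$ and $1+\sum_{n\geq1}\det(M_{[n]})X^n$ have Newton polygon $N_D$.
\item If $n<n'$ are consecutive vertices of $N_D$, then $M_{r,n'}\neq0$ for some $r\leq n+1$.
\item If $M'\equiv M\pmod{2^c}$ and all slopes of $D$ are less than $c$, then $M'\sim D$.
\end{enumerate}
\end{lemma}

\begin{proof}
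Write $M=GDG'$. Looking at rows, we see that every $n\times n$ minor of $D$ is divisible by $2^{N_D(n)}$. As $\wedge^nG\equiv\wedge^nG'\equiv I\pmod2$, we obtain
\[\wedge^nM\equiv\wedge^nD\pmod{2^{N_D(n)+1}}.\]
If $n$ is a vertex, then $\det D_{[n]}$ has valuation exactly $N_D(n)$, while a minor on any other set of $n$ rows has larger valuation. This proves (1), because the coefficient of $X^n$ in $\det(1-XM)$ is the trace of $\wedge^nM$ up to sign.

For (2), the minor of $D$ on the rows $1,\dots,n+1$ and the columns $1,\dots,n,n'$ equals $D_{n+1,n'}\det D_{[n]}$, whose valuation is exactly $N_D(n+1)$. Hence the same minor of $M$ is nonzero, and so is its last column. For (3), write $M'=GD\bigl(G'+D^{-1}G^{-1}(M'-M)\bigr)$.
\end{proof}

Let $Z$ be the square matrix, of the size required by the context, with ones just above the diagonal and zeros elsewhere. Thus $(ZM)_{ij}=M_{i+1,j}$ and $(MZ^{\mathsf T})_{ij}=M_{i,j+1}$, where entries outside the range of $M$ are read as $0$.

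\begin{definition}
A rectangular matrix $M$ is \emph{almost Hankel} if there are matrices $A\equiv Z$ and $B\equiv Z^{\mathsf T}\pmod2$ such that all entries of $AM+MB$ vanish, except possibly the bottom right one.
\end{definition}

\begin{proposition}\label{p:hankel}
Let $M$ be an almost Hankel $m\times\ell$ matrix of rank $m\geq1$. There is a standard $m\times m$ matrix $D$ such that $H_{[m]}\sim D$ for every $H\sim M$.
\end{proposition}

\begin{proof}
It suffices to show that $M\sim(D\ \ 0)$, since $H=G\,(D\ \ 0)\,G'$ gives $H_{[m]}=GDG'_{[m]}$. We use induction on $m$. After scaling, we may assume that the least valuation of an entry of $M$ is $0$. Reducing $AM+MB$ modulo $2$ gives
\[M_{i+1,j}\equiv M_{i,j+1}\pmod 2\qquad\text{for }(i,j)\neq(m,\ell).\]
So the parity of $M_{ij}$ depends only on $i+j$, and the case $i=m$ shows that $M_{ij}$ is even when $i+j>m+1$. Let $d+1$ be the largest value of $i+j$ for which $M_{ij}$ is odd. Then $d\leq m\leq\ell$, and
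\[M=\begin{pmatrix}C&C_1\\C_2&C_3\end{pmatrix}\]
where $C$ is a block of size $d$ and slope $0$, and $C_1,C_2,C_3\equiv0\pmod2$. Put
\[G=\begin{pmatrix}I&0\\-C_2C^{-1}&I\end{pmatrix},\qquad
G'=\begin{pmatrix}I&-C^{-1}C_1\\0&I\end{pmatrix},\qquad
M'=GMG'=\begin{pmatrix}C&0\\0&S\end{pmatrix}.\]
Then $M'\sim M$ and $S\equiv0\pmod2$. If $d=m$ we are done. Otherwise
\[(GAG^{-1})M'+M'(G'^{-1}BG')=G(AM+MB)G'=AM+MB,\]
because the last column of $G$ and the last row of $G'$ are those of the identity. The conjugates of $A$ and $B$ are still congruent to $Z$ and $Z^{\mathsf T}$, so the lower right part of this equation says that $S$ is almost Hankel. Its rank is $m-d$, so by induction $S\sim(D'\ \ 0)$ with $D'$ standard. The slopes of $D'$ are positive since $S\equiv0\pmod 2$, and we take $D=\diag(C,D')$.
\end{proof}

\begin{remark}
That Schur complements inherit equations of this kind is the basic principle of the theory of displacement structure \cite{ks}. For Hankel matrices over a field, elimination with anti-triangular blocks is classical; see \cite{gl}.
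\end{remark}

\section{The matrix of the Hecke operator}\label{s:hecke}

There is nothing to prove when $m=0$, so from now on $m\geq1$. Write $k=2h+2+\varepsilon$ with $\varepsilon\in\{0,1\}$, and set
\[a=h+1-\varepsilon,\qquad b=2h+1+\varepsilon=k-1,\qquad \ell=\lfloor b/3\rfloor.\]
Then $2k=4a+6\varepsilon$, so $m=\lfloor a/3\rfloor$, and we have
\[a+b=3h+2,\qquad m+\ell=h,\qquad m\leq\ell,\qquad 6m\leq k\leq3\ell+3.\]
We write $x\approx y$ when $x/y$ is a $2$-adic unit. For example,
\begin{equation}\label{eq:fact}
(2n)!\approx(2n+1)!\approx2^nn!.
\end{equation}

Let $t=64\Delta/E_4^3$ and $z=64\,V\Delta/\Delta$. We use the classical identities
\begin{equation}\label{eq:classical}
t=\frac{z}{(1+4z)^3},\qquad Vt=\frac{z^2}{(z+4)^3},\qquad
\frac{E_4}{VE_4}=\frac{4(1+4z)}{z+4},\qquad \frac{dt}{t}=\frac{E_6}{E_4}\frac{dq}{q}.
\end{equation}
The first two are Weber's formulas for the $j$-invariant \cite[Theorem 12.17]{cox}. The third follows by dividing them and taking a cube root. The last is Ramanujan's formula for the derivative of the $j$-invariant.

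For $s\geq1$ let $F_s=E_6^\varepsilon E_4^at^s$. Then $64^{-s}F_s\in q^s+q^{s+1}\ZZ\ps{q}$, and $F_1,\dots,F_m$ is a basis of $S_{2k}$. Let $T$ be the matrix of $T_2$ in this basis, so that $T_2F_s=\sum_rT_{rs}F_r$. Since $T_2F_s$ vanishes to order at least $s/2$ at $q=0$,
\begin{equation}\label{eq:band}
T_{rs}=0\qquad\text{for }s>2r.
\end{equation}

We compare $T$ with the $m\times\ell$ Cauchy matrix $K$ given by
\[K_{ij}=2^{h+\varepsilon}\,\frac{\gamma_a(i)\,\gamma_b(j)}{h+1-i-j},\qquad
\gamma_c(i)=\frac{2^i\,(h-i)!}{(i-1)!\,(c-3i)!}.\]
The denominators are positive because $i+j\leq m+\ell=h$.

\begin{proposition}\label{p:hecke}
There is a matrix $H\sim K$ with $T\equiv H_{[m]}\pmod{2^k}$.
\end{proposition}

\begin{proof}
Throughout, $1\leq r,s\leq m$.

\smallskip
\emph{Step 1: a residue formula.} Every $F\in q\QQ\ps q$ has a unique expansion in $F_1,F_2,\dots$, in which the coefficient of $F_r$ is $\Res\,(F/F_r)\,dt/t$. The residue can be computed in any of the parameters $q,t,z$. For $F=VF_s$ this coefficient lies in $64^{s-r}\ZZ$. As $6m\leq k$, the term $2^{2k-1}V$ contributes $0$ to $T_{rs}$ modulo $2^k$.

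For Laurent series $F$ and $F'$, the products $(UF)F'$ and $F\cdot VF'$ have the same constant term. So the contribution of $U$ is
\[\Res\,\frac{F_s}{VF_r}\,V\!\left(\frac{E_6}{E_4}\right)\frac{dq}q
=\Res\left(\frac{E_4}{VE_4}\right)^{a+\varepsilon}\frac{t^s}{(Vt)^r}\,\omega_\varepsilon,\]
where
\[\omega_0=\frac{d(Vt)}{2\,Vt}=\frac{(8-z)\,dz}{2z(z+4)},\qquad
\omega_1=\frac{dt}t=\frac{(1-8z)\,dz}{z(1+4z)}.\]
Put $w_r=z^{-2r}(z+4)^{3r-a-1}$, and for a polynomial $p(z)$ define
\[\Lambda_r(p)=2^{k-1}\Res_{z=0}\,p\,w_r\,dz,\qquad
\lambda_r(p)=\Lambda_r\bigl((8-z)^{1-\varepsilon}p\bigr).\]
Substituting \eqref{eq:classical}, we find
\begin{equation}\label{eq:res}
T_{rs}\equiv\lambda_r(p_s)\pmod{2^k},\qquad p_s=z^{s-1}(1+4z)^{a-3s}(1-8z)^\varepsilon.
\end{equation}

The binomial theorem gives
\begin{equation}\label{eq:moments}
\Lambda_r(z^n)=2^{3\varepsilon-1}4^{r+n}\binom{3r-a-1}{2r-1-n},
\end{equation}
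so $v_2(\lambda_r(z^n))\geq2n+3$. For $n\geq\ell$ the coefficient of $z^n$ in $p_s$ is divisible by $4^{\ell-m+1}$, so this term contributes to \eqref{eq:res} with valuation at least $4\ell-2m+5>k$. We may therefore replace $p_s$ in \eqref{eq:res} by its truncation $\bar p_s$ to degrees less than $\ell$.

\smallskip
\emph{Step 2: integration by parts.} For $n\geq0$ set
\[\beta_n=4^n\binom{3n-2a}{n},\qquad
\varphi_n=\sum_{i=0}^{n-1}4^i\binom{3n-2a}{i}z^{n-1-i}.\]
Then
\[z(z+4)\varphi_n'+\bigl((1-n)z+4(2n-2a+1)\bigr)\varphi_n=n\beta_n.\]
Indeed, the operator on the left sends $z^{n-1-i}$ to $-iz^{n-i}+4(3n-2a-i)z^{n-1-i}$, and the sum telescopes. Since $\bigl(z(z+4)w_r\bigr)'=\bigl((r+1-a)z+4-8r\bigr)w_r$, it follows that
\[\bigl(z(z+4)\varphi_nw_r\bigr)'=\bigl((a-r-n)(8-z)\varphi_n+n\beta_n\bigr)w_r.\]
A derivative has no residue, so
\begin{equation}\label{eq:parts}
(r+n-a)\,\Lambda_r\bigl((8-z)\varphi_n\bigr)=n\beta_n\Lambda_r(1).
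\end{equation}

\smallskip
\emph{Step 3: a change of basis.} For $1\leq j\leq\ell$ let $\psi_j=\varphi_j$ if $\varepsilon=0$, and $\psi_j=\beta_{j-1}-(8-z)\varphi_{j-1}$ if $\varepsilon=1$. By \eqref{eq:parts},
\[(r+j-h-1)\,\lambda_r(\psi_j)=
\begin{cases}\Lambda_r(1)\cdot j\beta_j&\text{if }\varepsilon=0,\\
(r-a)\Lambda_r(1)\cdot\beta_{j-1}&\text{if }\varepsilon=1.\end{cases}\]
By \eqref{eq:moments}, the rule $\binom{-x}{n}=\pm\binom{x+n-1}{n}$ and \eqref{eq:fact}, the two factors on the right are in both cases
\[\pm\frac{2^{2r-1+3\varepsilon}(h-r)!}{(2r-1)!\,(a-3r)!}\approx2^{3\varepsilon}\gamma_a(r)
\qquad\text{and}\qquad
\pm\frac{4^{j-\varepsilon}(2h+1-2j)!}{(j-1)!\,(b-3j)!}\approx2^{h-2\varepsilon}\gamma_b(j).\]
So the matrix $K'=(\lambda_r(\psi_j))_{r,j}$ is obtained from $K$ by multiplying rows and columns by units.

Each $\psi_j\in\ZZ[z]$ is monic of degree $j-1$ and congruent to $z^{j-1}$ modulo $2$. As $\bar p_s\equiv z^{s-1}\pmod 2$, we have $\bar p_s=\sum_jW_{js}\psi_j$ with integers $W_{js}\equiv\delta_{js}\pmod2$. Complete $W$ to an $\ell\times\ell$ matrix by appending the last $\ell-m$ columns of the identity. Then $H=K'W$ satisfies $H\sim K$ and $H_{rs}=\lambda_r(\bar p_s)\equiv T_{rs}\pmod{2^k}$.
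\end{proof}

\section{Computations with the Cauchy matrix}\label{s:cauchy}

We now check that Proposition \ref{p:hankel} applies to $K$. We use the notation $[x]_n=x(x-1)\cdots(x-n+1)$.

\begin{lemma}\label{l:almost}
The matrix $K$ is almost Hankel.
\end{lemma}

\begin{proof}
Set $\gamma_a(m+1)=\gamma_b(\ell+1)=0$. For $c\in\{a,b\}$ and $1\leq i\leq\lfloor c/3\rfloor$ we then have
\[\gamma_c(i+1)=R_c(i)\gamma_c(i),\qquad R_c(x)=\frac{2[c-3x]_3}{x(h-x)}.\]
The relation $a+b=3h+2$ gives $R_b(x)=-R_a(h-x)$. Let $\rho_c=2[c]_3/h$ be the residue of $R_c$ at $0$. The partial fraction expansion of $R_a$ is then
\[R_a(x)=54x+\text{constant}+\frac{\rho_a}{x}-\frac{\rho_b}{h-x}.\]
If $(i,j)\neq(m,\ell)$, then $h-i-j\neq0$, and so
\[\frac{R_a(i)+R_b(j)}{h-i-j}=\frac{R_a(i)-R_a(h-j)}{h-i-j}
=-54+\frac{\rho_a}{i(h-j)}+\frac{\rho_b}{j(h-i)}.\]
Multiplying by $2^{h+\varepsilon}\gamma_a(i)\gamma_b(j)$ yields
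\begin{equation}\label{eq:shift}
K_{i+1,j}+K_{i,j+1}=-54(h+1-i-j)K_{ij}+u_a(i)K_{1j}+u_b(j)K_{i1},
\end{equation}
where
\[u_c(i)=\frac{\rho_c\gamma_c(i)}{i\,\gamma_c(1)}=\frac{2^i}{i!}\cdot\frac{[c]_{3i}}{[h]_i}.\]

The quotient $[c]_{3i}/[h]_i$ is an integer. Indeed, $a\in\{h,h+1\}$, so the factors of $[a]_{3i}$ include $h,h-1,\dots,h-i+1$. Likewise $b\in\{2h+1,2h+2\}$, so the factors of $[b]_{3i}$ include the doubles of these numbers. Since $v_2(i!)<i$, we conclude that $u_c(i)\in2\ZZ_2$.

View $u_a,u_b$ as column vectors, let $e_1$ denote the first standard basis vector, and put
\[A=Z+54\diag(h+1-i)-u_ae_1^{\mathsf T},\qquad
B=Z^{\mathsf T}-54\diag(j)-e_1u_b^{\mathsf T}.\]
These are congruent to $Z$ and $Z^{\mathsf T}$ modulo $2$, and \eqref{eq:shift} says that $(AK+KB)_{ij}=0$ for $(i,j)\neq(m,\ell)$.
\end{proof}

\begin{lemma}\label{l:minors}
For $1\leq n\leq m$ we have $\det K_{[n]}=\pi_1\cdots\pi_n$, where
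\[\pi_n=2^{h+\varepsilon+2n}\,\frac{(h+1-2n)!\,(h-2n)!}{(a-3n)!\,(b-3n)!}.\]
In particular $K$ has rank $m$. Moreover $v_2(\pi_n)\leq k-2$.
\end{lemma}

\begin{proof}
Cauchy's formula reads
\[\det\left(\frac1{x_i+y_j}\right)=\frac{\prod_{i<j}(x_j-x_i)(y_j-y_i)}{\prod_{i,j}(x_i+y_j)}.\]
For $x_i=h+1-i$ and $y_j=-j$, the ratio of the determinants of orders $n$ and $n-1$ is therefore
\[\frac{(n-1)!^2}{(h+1-2n)\,[h-n]_{n-1}^2}=\frac{(n-1)!^2\,(h+1-2n)!\,(h-2n)!}{(h-n)!^2}.\]
Multiplying by $2^{h+\varepsilon}\gamma_a(n)\gamma_b(n)$ gives $\pi_n$.

Since $(h+1-2n)+(h-2n)\leq b-3n$, the product $(h+1-2n)!\,(h-2n)!$ divides $(b-3n)!$. As $2n\leq h$, we get $v_2(\pi_n)\leq2h+\varepsilon=k-2$.
\end{proof}

\section{The Buzzard-Calegari Conjecture}\label{s:bc}

It remains to recognize the factors $\kappa_n$ of Conjecture \ref{c:bc}.

\begin{lemma}\label{l:bc}
For $1\leq n\leq m$ we have $\kappa_n\approx\pi_n$.
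\end{lemma}

\begin{proof}
One or two applications of \eqref{eq:fact} give
\begin{align*}
(2k-8n)!&\approx2^{k+h+1-6n}(h+1-2n)!,\\
(2k-8n-3)!&\approx2^{k+h-2-6n}(h-2n)!,\\
(2k-6n-1)!&\approx2^{k-1-3n}(b-3n)!,\\
\frac{(2k-12n)!}{2k-12n-2}&\approx2^{k-1-6n}\,\frac{(k-6n)!}{k-6n-1}\approx2^{k+a-1-9n}(a-3n)!.
\end{align*}
In the last line we used $k-6n=2(a-3n)+3\varepsilon$. For $\varepsilon=0$ the denominator $k-6n-1$ is odd, and for $\varepsilon=1$ the fraction $(k-6n)!/(k-6n-1)$ is an odd multiple of $(2(a-3n)+1)!$. On substituting in $\kappa_n$, the exponents of $2$ add up to $2n+2h+1-a=h+\varepsilon+2n$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{t:main}}]
By Lemmas \ref{l:almost} and \ref{l:minors}, we may apply Proposition \ref{p:hankel} to $K$. It gives a standard matrix $D$ with $K_{[m]}\sim D$ and $H_{[m]}\sim D$, where $H$ is the matrix of Proposition \ref{p:hecke}.

By Lemma \ref{l:standard}(1) for $K_{[m]}$, the polygon $N_D$ is the Newton polygon of $1+\sum\pi_1\cdots\pi_nX^n$. By Lemma \ref{l:bc} this is $N_{\BC}$. Each of its slopes is an average of some of the numbers $v_2(\pi_n)$, and so is less than $k$. Since $T\equiv H_{[m]}\pmod{2^k}$, Lemma \ref{l:standard}(3) shows that $T\sim D$. Lemma \ref{l:standard}(1) for $T$ now gives
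\[N(P_{T_2})=N_D=N_{\BC},\]
which is (1).

If $n<n'$ are consecutive vertices, then $T_{r,n'}\neq0$ for some $r\leq n+1$ by Lemma \ref{l:standard}(2). So $n'\leq2n+2$ by \eqref{eq:band}. For $k\geq44$ we have $a\geq21$ and hence $m\geq7$. The last vertex $n\leq6$ is then followed by a vertex in $[7,14]$. This proves (2).

Finally, truncating a polynomial can only raise its Newton polygon, and truncating at a vertex leaves the polygon unchanged up to that vertex. So (3) follows from (1).
\end{proof}

\begin{remark}
Blocks of size greater than one do occur. In weight $30$ we have $h=a=6$ and $b=14$, and the entries of $K$ have valuations
\[\begin{pmatrix}6&6&10&12\\6&10&11&15\end{pmatrix}.\]
Here $D$ is a single block of size $2$, and both $T_2$-slopes equal $6$.
\end{remark}

Corollary \ref{cor} follows from the equality $N(P_{T_2})=N_D$: the $T_2$-slopes are the slopes of the blocks of $D$, and these are integers.

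\end{document}
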